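\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}

\title{Maximum Length-Constrained Flows in $\tO(h)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $h$-length flow sends flow only along paths of length at most $h$. Haeupler, Hershkowitz and Saranurak showed how to compute a $(1-\eps)$-approximate $h$-length flow and a certifying moving cut in $\tO(h^{17}/\eps^9)$ parallel time or randomized CONGEST rounds. Their deterministic CONGEST algorithm loses a further factor of $2^{O(\sqrt{\log n})}$. They asked whether the dependence on $h$ can be made linear.

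We show that it can. We give deterministic algorithms that take $\tO(h/\eps^6)$ CONGEST rounds, or $\tO(h/\eps^6)$ parallel time with $m$ processors. They work in directed graphs with general lengths and capacities, and they have no slack in the length constraint. For constant $\eps$ the number of rounds is optimal up to poly-log factors. We also round the flow into a combination of $\tO(h/\eps^3)$ integral flows. As an application, we deterministically find maximal sets of $h$-length disjoint paths in $\tO(h^2)$ rounds.
\end{abstract}

\section{Introduction}

A network that carries data from $S$ to $T$ is judged by how much it delivers and by how long the slowest piece takes. The following problem optimizes the first quantity subject to a bound on the second.
\begin{quote}
\textbf{Maximum Length-Constrained Flow:} In a digraph with arc lengths and capacities, send as much flow as possible from $S$ to $T$ along paths of length at most $h$.
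\end{quote}
Its dual solutions are called moving cuts. Computing the two together is a basic step in algorithms for disjoint paths \cite{HHS}, length-constrained expander decompositions \cite{HRG} and parallel min-cost flow \cite{HJLSW}.

Awerbuch, Khandekar and Rao \cite{AKR} gave distributed algorithms for the fractional problem in a different communication model. Altmanov\'a, Kolman and Voborn\'ik \cite{AKV} gave a sequential approximation scheme whose time is quadratic in $m$. The work closest to ours is that of Haeupler, Hershkowitz and Saranurak \cite{HHS}. They compute nearly integral $(1-\eps)$-approximate flows in $\tO(h^{17}/\eps^9)$ parallel time or randomized CONGEST rounds. Their deterministic CONGEST algorithm needs $\tO(h^{16}\rho_{CC}^{10}/\eps^7)$ more rounds, where $\rho_{CC}\le 2^{O(\sqrt{\log n})}$ measures the quality of distributed cycle covers.

Their method has since been made local \cite{HLS}, and has been extended to many commodities with $\tO(\poly(h,1/\eps))$ depth \cite{HJLSW}. To our knowledge, every previous bound is superlinear in $h$. This leaves the first open question of \cite{HHS}:
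\begin{quote}\centering\textit{Can we compute an $h$-length flow in about the time it takes to cross one of its paths?}
\end{quote}

\subsection{Our Contributions}

\paragraph{Length-Constrained Flows.} We answer this question positively with a deterministic $\tO(h/\eps^6)$-round algorithm. It uses no cycle covers, so the factor $2^{O(\sqrt{\log n})}$ also disappears. The same algorithm takes $\tO(h/\eps^6)$ parallel time with $m$ processors, and hence $\tO(mh/\eps^6)$ sequential time. We keep the near-integrality of \cite{HHS}, with fewer integral flows and a smaller support. See Section~\ref{sec:main}.

\paragraph{Applications.} We obtain deterministic CONGEST algorithms that $O(h)$-approximate maximum $h$-length disjoint paths in $\tO(h)$ rounds and find maximal ones in $\tO(h^2)$ rounds. The bounds in \cite{HHS} are $\tO(h^{17}+h^{16}\rho_{CC}^{10})$ and $\tO(h^{18}+h^{17}\rho_{CC}^{10})$ respectively. We also extend our fractional algorithm to many commodities. See Sections~\ref{sec:paths} and~\ref{sec:multi}.

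\section{Notation and Conventions}

\paragraph{Digraphs.} The input $D=(V,A)$ has $n$ vertices, $m$ arcs, integer lengths $\ell_a\ge1$, integer capacities $U_a\ge 0$ and disjoint sets $S,T\subseteq V$. All vertices know $h$, $\eps$ and a number $N=\poly(n)$ that bounds $n,m,h,1/\eps$ and $\sum_aU_a$. We hide $\poly(\log N)$ factors in $\tO$, and a \emph{word} has $O(\log N)$ bits. We write $\tau$ for an error of the form $N^{-c}$, where the constant $c$ is as large as we need.

\paragraph{Flows.} A flow $f$ assigns values $f_P\ge0$ to $S$-$T$ walks $P$, and $\val(f)=\sum_Pf_P$. The \emph{load} $f(a)$ counts a walk once for each time it uses $a$. The flow is \emph{feasible} if $f(a)\le U_a$ for all $a$. Erasing the loops of a walk does not raise its length, weight or loads, so allowing walks does not change the problem.

\paragraph{The Expanded DAG.} The DAG $D^{(h)}$ has nodes $(v,t)$ for $0\le t\le h$. Each arc $a=(u,v)$ has a \emph{copy} from $(u,t)$ to $(v,t+\ell_a)$ whenever $t+\ell_a\le h$. The sources are $S\times\{0\}$, the sinks are the nodes over $T$, and all other nodes are \emph{internal}. Flows on walks of length at most $h$ correspond to ordinary flows in $D^{(h)}$. We represent $f$ by its \emph{timed values} $f(a,t)$ on the copies. This is the CONGEST output format of \cite{HHS} with time reversed.

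\paragraph{Models.} Our parallel model is the EREW PRAM. In CONGEST, each arc is a two-way link that carries one word per round, and local computation is free. ``In time $X$'' means deterministically both in $X$ rounds and in parallel time $X$ with $m$ processors. The deterministic algorithm of \cite{HHS} lets the link of $a$ carry $U_a$ words per round. We call this the \emph{bandwidth convention} and use it only in Section~\ref{sec:round}. For poly-log capacities it affects no $\tO$ bound.

\section{Length-Constrained Flows, Moving Cuts and Main Result}\label{sec:main}

\begin{definition}
An \emph{$h$-length flow} is a feasible flow on walks of length at most $h$, and $\OPT$ is the largest value of such a flow. A \emph{moving cut} is a vector $w\ge0$ of arc weights that gives every $S$-$T$ walk of length at most $h$ weight at least $1$. A pair $(f,w)$ is \emph{$(1\pm\eps)$-approximate} if $\val(f)\ge(1-\eps)\sum_aU_aw_a$.
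\end{definition}

By weak duality, every moving cut has $\sum_aU_aw_a\ge\OPT$. Our main result is the following.

\begin{theorem}\label{thm:main}
One can deterministically compute a $(1\pm\eps)$-approximate pair $(f,w)$ of an $h$-length flow and a moving cut in:
\begin{enumerate}
\item parallel time $\tO(h/\eps^6)$ with $m$ processors;
\item CONGEST time $\tO(h/\eps^6)$.
\end{enumerate}
Moreover, one can ensure that $f=\eta\sum_{j=1}^kf_j$, where $\eta=\tilde\Theta(\eps^2)$, $k=\tO(h/\eps^3)$ and each $f_j$ is an integral $h$-length flow on simple paths. In CONGEST this takes no more time under the bandwidth convention. In parallel it adds time $\tO(h\cdot\min\{h,U_{\max}/\eps\})$, where $U_{\max}=\max_a U_a$, and yields a flow on $\tO(m/\eps^2)$ paths.
\end{theorem}

Any CONGEST algorithm needs $\Omega(h)$ rounds. Indeed, on a path of $h$ unit arcs that starts in $S$, the flow on the first arc depends on whether the last vertex is in $T$. For comparison, \cite{HHS} has $k=\tO(h/\eps^4)$ and support size $\tO(mh^{10}/\eps^7)$.

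We begin with some pruning. We delete the arcs of capacity $0$ and give them weight $1$. We then delete the arcs that enter $S$ or leave $T$, and after that the arcs that lie on no $S$-$T$ walk of length at most $h$. These get weight $0$. Two breadth-first searches of depth $h$ suffice for this. Every short walk that avoids the arcs of capacity $0$ contains a surviving one, so neither $\OPT$ nor the feasibility of a cut changes. If no arc remains we are done, so from now on $\OPT\ge1$. We also assume that $\eps$ is a power of two below a small constant.

Given weights $w$, let $\R(H,W)$ be the set of $S$-$T$ walks of length at most $H$ and weight at most $W$. Let $\OPT(H,W)$ be the largest value of a feasible flow on these walks. It is at least $1$ unless $\R(H,W)$ is empty.

\section{Technical Highlights and Overview of Approach}

As in \cite{HHS}, the outer loop is a batched form of the multiplicative weights method of Garg and K\"onemann \cite{GK}. It sends flow on short, light walks and raises the weights of their arcs until no such walk is left. We differ in how this flow is found and rounded.

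\paragraph{Acceleration in Place of Blocking Flows.} The total load of an $h$-length flow is at most $h$ times its value. For this reason Sherman's area convexity \cite{She} finds a constant-factor approximation in $\tO(h)$ iterations. Existing versions \cite{She,JT,GKZ} normalize a vector globally in every iteration, which we cannot afford. In Section~\ref{sec:solver} we give a version in which an iteration is one exchange between neighbors. On $D^{(h)}$ this would still take $\tO(h^2)$ rounds, since each link has to serve $h$ copies.

\paragraph{Clocks in Place of Copies.} The main new idea reduces the $h$ copies to $\tO(1/\eps^3)$. Coarsening time is a standard way to shrink an expanded network \cite{FS}, but it introduces slack in the length. We remove this slack by scaling.

Suppose that $\R(H-\Delta,W+\gamma)$ is already empty. Consider a prefix of a walk in $\R(H,W)$. Its last vertex and its approximate weight determine its length up to $\Delta$, since otherwise we could swap in a much shorter prefix. So we only have to track a deviation of size $O(\Delta)$ from a known potential. A coarse counter with unbiased random rounding does this up to an error well below $\Delta$ (Section~\ref{sec:clocks}). That is accurate enough to halve the gap between $h+1$ and the lengths already eliminated. After $O(\log h)$ halvings the constraint is exact (Section~\ref{sec:mw}). We only ever compute expectations, so the algorithm is deterministic.

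\paragraph{Rounding without Cycle Covers.} Like \cite{HHS}, we round bit by bit along Euler trails, following Cohen \cite{Coh}. We cut the trails into short pieces, as is done in distributed degree splitting \cite{GHK}. Up to $h$ pieces share a link, so we need to schedule their messages deterministically. We do this by derandomizing random delays \cite{LMR} while the pieces grow (Section~\ref{sec:round}). The deterministic scheduler of \cite{HPR} does not apply here, because it needs the network and the possible paths in advance.

\section{Preliminaries}

The first lemma is a form of the subflow extraction in \cite[\S9.2]{HHS}.

\begin{lemma}\label{lem:repair}
Let $z\ge0$ assign multiples of $\nu$ to the copies of $D^{(h)}$, and let $I$ be the sum of $|\inn-\out|$ over the internal nodes. In time $\tO(h)$ one can find a flow $z'\le z$ in multiples of $\nu$ whose value is at least the outflow of $z$ from the sources minus $I$.
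\end{lemma}
\begin{proof}
Sweep forward in time, lowering each internal node's outflow to at most its inflow. This does not increase $\sum(\inn-\out)_+$, so the sinks receive the claimed amount. Then sweep backward, lowering each internal node's inflow to its outflow.
\end{proof}

The next lemma is a standard variant of Freedman's inequality.

\begin{lemma}\label{lem:mart}
Let $X_1,X_2,\dots$ be martingale differences with $|X_k|\le s$. Suppose that $X_k$ has conditional variance at most $sz_k$, where $z_k$ is determined by the past. For $0<\vartheta\le1$, with probability at least $1-2e^{-\Lambda}$, all $k$ satisfy $|\sum_{i\le k}X_i|\le\vartheta\sum_{i\le k}z_i+s\Lambda/\vartheta$.
\end{lemma}
\begin{proof}
Since $e^x\le1+x+x^2$ on $[-1,1]$, both processes $\exp\big(\sum_{i\le k}(\pm\vartheta X_i-\vartheta^2z_i)/s\big)$ are supermartingales. Each of them ever exceeds $e^\Lambda$ with probability at most $e^{-\Lambda}$.
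\end{proof}

We use three known results for rounding.

\begin{lemma}[\cite{BR}]\label{lem:tail}
Let $\kappa\ge4$ be even, and let $X$ be a sum of $\kappa$-wise independent variables in $[0,1]$. Then $\Pr[|X-\mathbb EX|\ge z]\le8\big((\kappa\,\mathbb EX+\kappa^2)/z^2\big)^{\kappa/2}$.
\end{lemma}

\begin{lemma}[\cite{GKu,RG}; see {\cite[\S5.3]{HHS}}]\label{lem:cover}
In $\tO(d)$ deterministic CONGEST rounds one can compute $\tO(1)$ partitions of $V$ into clusters such that every ball of radius $d$ lies in some cluster. Each cluster is spanned by a tree of depth $\tO(d)$, and each vertex is in $\tO(1)$ trees.
\end{lemma}

\begin{lemma}[\cite{GG}]\label{lem:lattice}
Let $M$ be a matrix of size $N^{O(1)}$ and $p$ a vector, both with entries in $[0,1]$. One can deterministically find a $0/1$ vector $q$ with $|(Mq-Mp)_i|=O(\sqrt{(Mp)_i\log N}+\log N)$ for all $i$. This takes $\tO(1)$ depth and work near-linear in the dimensions and the number of nonzeros of $M$.
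\end{lemma}

\section{Local Flow Computation in Stochastic Networks}\label{sec:solver}

In this section we give our accelerated solver. It runs on the following objects.

\begin{definition}
A \emph{$K$-state network} over $D$ has one \emph{start state} at each vertex of $S$, no states at $T$, and at most $K$ \emph{inner states} at every other vertex. An \emph{action} $j$ consists of an arc $a=(u,v)$ and a state at $u$. A particle that takes $j$ crosses $a$. It then moves to one of $O(1)$ states $\sigma$ at $v$ with probability $p_j(\sigma)$, or is \emph{delivered} with probability $c_j$ (only if $v\in T$), or dies.
\end{definition}

The probabilities are words known to both ends of $a$, and $K\le N^{O(1)}$. For a vector $x\ge0$ indexed by the actions, let $x(a)$ be its sum over the actions on $a$. Let $\out_\sigma(x)$ be its sum over the actions out of $\sigma$, and let $\inn_\sigma(x)=\sum_jp_j(\sigma)x_j$. Define
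\[
\Gamma(x)=\ip cx-\sum_{\sigma\text{ inner}}\big(\out_\sigma(x)-\inn_\sigma(x)\big)_+-\sum_a\big(x(a)-U_a\big)_+ .
\]
A \emph{policy} injects a mass of particles into each action out of a start state. At each inner state it picks an action, or stops, with fixed probabilities. It is \emph{feasible} if the expected mass that crosses each arc $a$ is at most $U_a$.

\begin{theorem}\label{thm:solver}
In time $\tO(Kh)$ one can compute a feasible policy that delivers expected mass at least $\Gamma(x)-\|x\|_1/(10h)-1/10$ for every $x$ with entries in $[0,N]$.
\end{theorem}

\subsection{From Vectors to Policies}

\begin{lemma}\label{lem:policy}
Every $x\ge0$ yields, by local computation, a feasible policy that delivers at least $\Gamma(x)$. In particular, $\Gamma(x)\le N$.
\end{lemma}
\begin{proof}
First scale down the actions on each overloaded arc until $x(a)=U_a$. Lowering $x_j$ by $\delta$ gains $\delta$ in the last term of $\Gamma$. It loses at most $c_j\delta+(1-c_j)\delta$ in the other terms, so $\Gamma$ does not fall.

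Now inject mass $x_j$ into each action $j$ out of a start state. At an inner state $\sigma$, take action $j$ with probability $x_j/M_\sigma$, where $M_\sigma=\max\{\inn_\sigma(x),\out_\sigma(x)\}$. Let $z_j$ be the expected mass that takes $j$. By induction on the number of steps, $z\le x$, so the policy is feasible. At each inner state,
\[
\out_\sigma(x-z)\le M_\sigma-\inn_\sigma(z)=\inn_\sigma(x-z)+\big(\out_\sigma(x)-\inn_\sigma(x)\big)_+ .
\]
Sum this over $\sigma$. The left sides sum to $\|x-z\|_1$, and $\sum_\sigma\inn_\sigma(x-z)\le\|x-z\|_1-\ip c{x-z}$. Hence the delivered mass $\ip cz$ is at least $\Gamma(x)$. It is also at most $\|z\|_1\le N$.
\end{proof}

\subsection{Maximizing $\Gamma$ without Normalization}

Let $B$ be the matrix with a row $\out_\sigma-\inn_\sigma$ for each inner state and a row $x(a)$ for each arc. Let $b$ be $0$ on the former rows and $U_a$ on the latter. Every column of $B$ has $\ell_1$-norm at most $3$. Moreover, $\Gamma(x)$ is the minimum of
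\[
\Lag(x,y)=\ip cx-\ip y{Bx-b}
\]
over the box of vectors $y$ with entries in $[0,1]$. We combine Sherman's regularizer, in the form used in \cite{JT}, with an extrapolation step in the style of \cite{CP}. Absolute values, squares, products and exponentials of vectors are entrywise.

Let $\alpha=1/200$, $x_0=\tau\mathbf 1$, $y_0=0$ and $e_0=0$. For $i\ge0$ write $u_i=c-B^\top y_i$ and $q_i=|B|^\top y_i^2$. Iteration $i\ge1$ has three steps.
\begin{enumerate}
\item Set $x_i=x_{i-1}\exp(\alpha(u_{i-1}+e_{i-1}))$.
\item Choose $y_i$ in the box so as to maximize, up to an additive $\tau$,
\[\Psi_i(y)=\sum_{r=1}^i\ip y{Bx_r-b}-\ip{x_i}{|B|^\top y^2}.\]
\item Set $e_i=(u_i-u_{i-1})-(q_i-q_{i-1})$.
\end{enumerate}
Let $\KL(x,x')=\sum_j(x_j\ln(x_j/x'_j)-x_j+x'_j)$.

\begin{lemma}\label{lem:regret}
For all $R\ge1$ and $x\ge0$, the average $\bar x$ of $x_1,\dots,x_R$ satisfies
\[
R\big(\Gamma(x)-\Gamma(\bar x)\big)+\|x_R\|_1\le200\KL(x,x_0)+206\|x\|_1+3R\tau .
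\]
\end{lemma}
\begin{proof}
Let $d_i=|B|^\top|y_i-y_{i-1}|$ and $\rho_i=|B|^\top(y_i-y_{i-1})^2$, with $d_0=\rho_0=0$. Entrywise we have
\[
d_i\le3,\qquad d_i^2\le3\rho_i,\qquad|u_i-u_{i-1}|\le d_i,\qquad|q_i-q_{i-1}|\le2d_i,\qquad|e_i|\le3d_i .
\]
In particular $|u_i+e_i|\le13$, so $x_i\le\frac32x_{i-1}$. All sums below run over $1\le i\le R$.

\emph{The $y$ iterates.} Compare $y_{i-1}$ with the midpoint of $y_{i-1}$ and $y_i$. Since $\Psi_{i-1}$ is quadratic and $y_{i-1}$ nearly maximizes it,
\[
\Psi_{i-1}(y_i)\le\Psi_{i-1}(y_{i-1})+2\tau-\tfrac12\ip{x_{i-1}}{\rho_i}.
\]
Also $\Psi_i(y_i)=\Psi_{i-1}(y_i)+\ip{y_i}{Bx_i-b}-\ip{x_i-x_{i-1}}{q_i}$ and $\Psi_0(y_0)=0$. Finally, every $y$ in the box has $\Psi_R(y_R)\ge\sum_i\ip y{Bx_i-b}-3\|x_R\|_1-\tau$. Together these give
\begin{equation}\label{eq:y}
\sum_i\big(\Lag(x_i,y_i)-\Lag(x_i,y)\big)\le3\|x_R\|_1+3R\tau-\sum_i\ip{q_i}{x_i-x_{i-1}}-\tfrac12\sum_i\ip{x_{i-1}}{\rho_i}.
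\end{equation}

\emph{The $x$ iterates.} Let $k_i=e_i+q_i$, so that $k_0=0$ and $|k_i|\le6$. We have $\Lag(x,y_i)-\Lag(x_i,y_i)=\ip{u_i}{x-x_i}$ and $u_i=(u_{i-1}+e_{i-1})+(k_i-k_{i-1})$. For the first bracket, step 1 gives
\[
\alpha\ip{u_{i-1}+e_{i-1}}{x-x_i}=\KL(x,x_{i-1})-\KL(x,x_i)-\KL(x_i,x_{i-1}).
\]
For the second bracket we sum by parts. This yields
\begin{align}
\sum_i\big(\Lag(x,y_i)-\Lag(x_i,y_i)\big)={}&\tfrac1\alpha\Big(\KL(x,x_0)-\KL(x,x_R)-\sum_i\KL(x_i,x_{i-1})\Big)\nonumber\\
&+\ip{k_R}{x-x_R}+\sum_i\ip{k_{i-1}}{x_i-x_{i-1}}.\label{eq:x}
\end{align}

\emph{The cross terms.} Adding \eqref{eq:y} and \eqref{eq:x} leaves the terms $\ip{k_{i-1}-q_i}{x_i-x_{i-1}}$. Here
\[(k_{i-1}-q_i)^2\le(3d_{i-1}+2d_i)^2\le39(\rho_{i-1}+\rho_i).\]
Since $x_i\le\frac32x_{i-1}$, we have $\KL(x_i,x_{i-1})\ge\frac13\|(x_i-x_{i-1})^2/x_{i-1}\|_1$. By the AM--GM inequality,
\[
\ip{k_{i-1}-q_i}{x_i-x_{i-1}}\le\tfrac1\alpha\KL(x_i,x_{i-1})+30\alpha\ip{x_{i-1}}{\rho_{i-1}+\rho_i}.
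\]
The last terms sum to at most $75\alpha\sum_i\ip{x_{i-1}}{\rho_i}$. So the negative terms of \eqref{eq:y} and \eqref{eq:x} absorb the cross terms, and
\[
\sum_i\big(\Lag(x,y_i)-\Lag(x_i,y)\big)\le200\KL(x,x_0)-200\KL(x,x_R)+6\|x\|_1+9\|x_R\|_1+3R\tau .
\]
Now $\KL(x,x_R/2)\ge0$ implies $\KL(x,x_R)\ge\frac12\|x_R\|_1-\|x\|_1$. To finish, use $\Lag(x,y_i)\ge\Gamma(x)$ and choose $y$ with $\Lag(\bar x,y)=\Gamma(\bar x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solver}]
If $x$ has entries in $[0,N]$, then $\KL(x,x_0)\le\|x\|_1\ln(N/\tau)+\|x_0\|_1$. So for $R=\Theta(h\log N)$ we get $\Gamma(\bar x)\ge\Gamma(x)-\|x\|_1/(10h)-1/20$. We apply Lemma~\ref{lem:policy} to $\bar x$, rounding down to words, which costs less than $1/20$.

It remains to implement an iteration. Lemma~\ref{lem:regret} with $x=0$ shows that $\|x_i\|_1\le iN+O(1)$, and the next iterate is at most $\frac32$ times larger. Step 2 separates into one quadratic for each row, and the coefficients of these quadratics are polynomially bounded. Hence it suffices to know the iterates $x_r$ to inverse-polynomial accuracy and to use words for the entries of $y_i$. Both ends of an arc can compute $\ln x_i$ on its actions from the earlier $y$ values of its own row and of the states at its two ends. So an iteration sends $O(K)$ words over each link and takes $\tO(Km)$ work in $\tO(1)$ depth.
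\end{proof}

\section{Compressing the Expanded DAG with Clocks}\label{sec:clocks}

In this section we build the subroutine for our multiplicative weights algorithm. Its numerical inputs, including the weights $w\ge0$, are fixed-point words.

\begin{theorem}\label{thm:oracle}
Let $\gamma\le1$, $\theta\le1$ and $\Delta$ be powers of two, let $0\le W\le2$, and let $H+\theta\Delta<h+1$. Suppose that $\R(H-\Delta,W+\gamma)=\emptyset$. Then there is a feasible flow $g$ on $\R(H+\theta\Delta,W+\theta\gamma)$ with $\val(g)\ge\OPT(H,W)/2$ whose timed values can be computed to within $\tau$ in time $\tO(h/(\theta^4\gamma^3))$.
\end{theorem}

\subsection{Smoothed Distance Potentials}

For $\xi\ge0$, let $\pi_v(\xi)$ be the least length of an $S$-$v$ walk of weight at most $\xi$, capped at $h+1$. Define
\[
p_v(\xi)=\frac4\gamma\int_{\xi+\gamma/4}^{\xi+\gamma/2}\pi_v(x)\,dx .
\]
We call the pair $(v,\xi)$ \emph{flat} if $\pi_v(\xi+\gamma/4)-\pi_v(\xi+3\gamma/4)\le\Delta$.

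\begin{lemma}\label{lem:pin}
The potentials have the following properties.
\begin{enumerate}
\item Each $p_v$ is non-increasing, $p_v=0$ for $v\in S$, and $p_v(\xi+w_a)\le p_u(\xi)+\ell_a$ for $a=(u,v)$.
\item If $(v,\xi)$ is flat and $0\le d\le\gamma/4$, then $p_v(\xi)-p_v(\xi+d)\le4d\Delta/\gamma$.
\item Suppose a walk in $\R(H,W)$ has a prefix that ends at $v$, with length $\ell'$ and weight $w'$. If $|\xi-w'|\le\gamma/4$, then $(v,\xi)$ is flat and $\ell'-\Delta\le p_v(\xi)\le\ell'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Property 1 holds for $\pi$ and is preserved by averaging. For property 2, the difference equals
\[\frac4\gamma\int_0^d\big(\pi_v(\xi+\gamma/4+x)-\pi_v(\xi+\gamma/2+x)\big)dx,\]
and the integrand is at most $\Delta$.

For property 3, the prefix shows that $\pi_v(w')\le\ell'$. If $\pi_v(w'+\gamma)\le\ell'-\Delta$, then replacing the prefix would give a walk in $\R(H-\Delta,W+\gamma)$, which is empty. So $\pi_v$ takes values in $(\ell'-\Delta,\ell']$ on $[w',w'+\gamma]$. This interval contains $[\xi+\gamma/4,\xi+3\gamma/4]$.
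\end{proof}

\subsection{The Clock Network}

Let $\Lambda=\Theta(\log N)$ be large and let $\vartheta=\theta\gamma/100$. Let $s_w$ be the largest power of two that is at most $\vartheta^2/\Lambda$, and let $s_\ell=s_w\Delta/\gamma$. To \emph{round} a number to a grid means to move it at random to one of the two neighboring grid points, preserving its expectation. If the grid has spacing $s$ and the number is at distance $z$ from the grid, the variance is at most $sz$.

A particle walks from $v_0\in S$ along arcs $a_1,a_2,\dots$ to vertices $v_1,v_2,\dots$. Let $\ell_k$ and $w_k$ be the true length and weight of its first $k$ arcs. It carries a weight clock $\xi$ and a length clock $\zeta$, both initially $0$. On crossing $a_k$ it does the following.
\begin{enumerate}
\item It rounds $\xi_{k-1}+w_{a_k}$ to a point $\xi_k$ of $s_w\mathbb Z$.
\item It then rounds $\zeta_{k-1}+\ell_{a_k}$ to a point $\zeta_k$ of $p_{v_k}(\xi_k)+s_\ell\mathbb Z$.
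\end{enumerate}
A triple $(v,\xi,\zeta)$ is \emph{live} if $(v,\xi)$ is flat, $\xi\le W+\theta\gamma/2$ and $|\zeta-p_v(\xi)|\le2\Delta$. The particle dies when its triple is not live. At $T$ it is delivered if its triple is live and $\zeta\le H+\theta\Delta/2$, and it dies otherwise. This defines a $K$-state network with
\[K=O\big((1/s_w)(\Delta/s_\ell)\big)=\tO\big(1/(\theta^4\gamma^3)\big).\]

\begin{lemma}\label{lem:clock}
However the particle chooses its arcs, even adaptively, the following hold with probability at least $1-4e^{-\Lambda}$.
\begin{enumerate}
\item \textbf{Soundness:} If it is delivered, then its walk is in $\R(H+\theta\Delta,W+\theta\gamma)$.
\item \textbf{Completeness:} If it is following a fixed walk of $\R(H,W)$, then it is delivered.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r_k=p_{v_{k-1}}(\xi_{k-1})+\ell_{a_k}-p_{v_k}(\xi_k)$. The number rounded in step 1 is within $w_{a_k}$ of its grid. The number rounded in step 2 is within $|r_k|$ of its grid, and $r_k$ is determined before that rounding. Write $E_k=|\zeta_k-\ell_k|$. By Lemma~\ref{lem:mart}, with probability at least $1-4e^{-\Lambda}$ all $k$ satisfy
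\begin{equation}\label{eq:conc}
|\xi_k-w_k|\le\vartheta(w_k+1)\qquad\text{and}\qquad E_k\le\vartheta\Big(\sum_{i\le k}|r_i|+\Delta/\gamma\Big).
\end{equation}
Assume this from now on. If $w_k\le3$, the first inequality gives $|\xi_k-w_k|\le\theta\gamma/25$.

We claim that $E_k\le\theta\Delta/2$ whenever
\begin{equation}\label{eq:hyp}
w_k\le3,\qquad(v_i,\xi_i)\text{ is flat for all }i\le k,\qquad\ell_k-p_{v_k}(\xi_k)\le2\Delta+E_k .
\end{equation}
Indeed, let $d=\xi_{i-1}+w_{a_i}-\xi_i$, so that $d\le\min\{w_{a_i},s_w\}$. By Lemma~\ref{lem:pin}(1), $r_i\ge p_{v_i}(\xi_i+d)-p_{v_i}(\xi_i)$. This is nonnegative if $d\le0$. Otherwise it is at least $-4w_{a_i}\Delta/\gamma$ by Lemma~\ref{lem:pin}(2). So the negative parts of $r_1,\dots,r_k$ sum to at most $12\Delta/\gamma$. The sum of the $r_i$ themselves telescopes to $\ell_k-p_{v_k}(\xi_k)$. Therefore
\[\sum_{i\le k}|r_i|\le2\Delta+E_k+24\Delta/\gamma .\]
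By \eqref{eq:conc}, $E_k\le\vartheta(27\Delta/\gamma+E_k)$, which proves the claim.

For soundness, suppose the particle is delivered at step $k$. Then $\xi_k\le W+\theta\gamma/2\le2.5$, so \eqref{eq:conc} gives $w_k\le3$ and hence $w_k\le W+\theta\gamma$. All its triples were live, so \eqref{eq:hyp} holds. Thus $\ell_k\le\zeta_k+\theta\Delta/2\le H+\theta\Delta$.

For completeness, every prefix has $w_k\le W\le2$, so $|\xi_k-w_k|\le\theta\gamma/25$. By Lemma~\ref{lem:pin}(3), every pair $(v_k,\xi_k)$ is flat and $0\le\ell_k-p_{v_k}(\xi_k)\le\Delta$. So \eqref{eq:hyp} holds and $E_k\le\theta\Delta/2$ for all $k$. It follows that every triple is live and that the last one has $\zeta_k\le H+\theta\Delta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Let $\phi_v(t)$ be the least weight of an $S$-$v$ walk of length at most $t$. Bellman--Ford computes it for all $t\le h$ in time $\tO(h)$. Then $\pi_v(\xi)$ is the number of $t\in\{0,\dots,h\}$ with $\phi_v(t)>\xi$. So each vertex can compute flatness and $p_v$ exactly at the relevant grid points and send them to its neighbors. This builds the clock network, to which we apply Theorem~\ref{thm:solver}.

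Let $g$ give each walk of $\R(H+\theta\Delta,W+\theta\gamma)$ the expected mass that the resulting policy delivers along it. This flow is feasible. The policy injects mass at most $N$, so by soundness it delivers at most $4e^{-\Lambda}N\le\tau/2$ along other walks.

Suppose $F=\OPT(H,W)$ is nonzero, so that $F\ge1$. Send particles along the walks of a flow that attains $F$, and let $x_j$ be the expected mass that takes action $j$. Then $x$ incurs no penalty in $\Gamma$, and completeness gives $\Gamma(x)\ge0.9F$. Each walk has at most $h$ arcs, so $\|x\|_1\le hF$. Hence $\val(g)\ge0.9F-0.1F-0.1-\tau\ge F/2$.

It remains to compute the timed values. A forward sweep over $t=0,\dots,h$ finds the mass in each state that has travelled true length $t$. A backward sweep finds the probability that such a particle is delivered with total length at most $h$. Combining them gives, for each $(a,t)$, the mass that enters $a$ at length $t$ and is delivered in time. This exceeds $g(a,t)$ by at most $\tau/2$. Both sweeps take time $\tO(Kh)$. They are substochastic, so rounding errors only add up and word precision suffices.
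\end{proof}

\section{Computing Length-Constrained Flows and Moving Cuts}\label{sec:mw}

We now prove the first half of Theorem~\ref{thm:main}. Let $C=\lceil\log_{1+\eps}(3N/\eps^2)\rceil$ and $\Phi=C/\eps$. Let $\Delta_0$ and $J$ be the least powers of two that exceed $h$ and $\log_2N$ respectively. Let $\theta=1/(4J)$, and let $\gamma$ be the largest power of two that is at most $\eps/(2\log_2\Delta_0)$.

\paragraph{Algorithm.} Start with $w=0$. Run the following for each \emph{phase} $i=1,\dots,\Phi$.
\begin{enumerate}
\item Set $w_a\gets\max\{w_a/(1+\eps),\,\eps^2/N\}$ for all $a$, and set $W\gets1+\eps$.
\item For each \emph{stage} $\Delta=\Delta_0,\Delta_0/2,\dots,2$:
\begin{enumerate}
\item Let $H_j=h+1-\Delta/4-j\theta\Delta$ and $W_j=W-\gamma-j\theta\gamma$ for $0\le j\le J$.
\item For each \emph{step} $j=1,\dots,J$, repeat the following $4C$ times. Get $g$ from Theorem~\ref{thm:oracle} with bounds $(H_j,W_j)$, and set $w_a\gets(1+\eps)^{g(a)/U_a}w_a$ for all $a$.
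\item Set $W\gets W-2\gamma$.
\end{enumerate}
\item Record $w^{(i)}=w$.
\end{enumerate}
Return $\bar w=\frac1\Phi\sum_iw^{(i)}$ and $f=\frac1{\Phi+C}\sum g$, where the last sum is over all calls.

Each new weight is computed from an upper estimate of $g(a)$ and rounded up to a word. We choose $\tau$ so that these errors total at most $\eps^2/N$ on each arc over the whole run.

\begin{lemma}\label{lem:clear}
Every call satisfies the hypothesis of Theorem~\ref{thm:oracle}, every $w^{(i)}$ is a moving cut, and $f$ is an $h$-length flow.
\end{lemma}
\begin{proof}
We show by induction that each stage starts with $\R(h+1-\Delta,W)=\emptyset$. This is clear for $\Delta=\Delta_0$. Weights only grow within a phase, so this set stays empty during the stage. It contains $\R(H_j-\Delta,W_j+\gamma)$, so the calls of the stage are valid.

A flow $g$ of step $j$ is supported on $\R(H_{j-1},W_{j-1})$. Its walks therefore have integer length less than $h+1$ and weight at most $1+\eps$. In particular, $g$ uses no arc of weight above $1+\eps$, so all weights stay in $[\eps^2/N,3]$. Each call raises $\log_{1+\eps}w_a$ by at least $g(a)/U_a$. Hence the flows of one phase put a total load of at most $CU_a$ on $a$. Each new phase lowers $\log_{1+\eps}w_a$ by at most $1$, so all flows together put a load of at most $(\Phi+C)U_a$ on $a$. Thus $f$ is feasible.

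Let $F_j$ be the value of $\OPT(H_j,W_j)$ at the end of step $j$, with $F_0\le N$ taken at the start of the stage. Each of the $4C$ flows of step $j$ has value at least $F_j/2$. Their sum divided by $C$ is feasible, and it is supported on $\R(H_{j-1},W_{j-1})$ for the weights at the start of the step. Therefore $2F_j\le F_{j-1}$, and so $F_J<1$. This means that $\R(H_J,W_J)$ is empty. Since $H_J=h+1-\Delta/2$ and $W_J\ge W-2\gamma$, the induction continues.

After the last stage we have $\R(h,W)=\emptyset$ and $W\ge1$. So $w^{(i)}$ is a moving cut.
\end{proof}

\begin{lemma}\label{lem:gap}
We have $\val(f)\ge(1-O(\eps))\sum_aU_a\bar w_a$.
\end{lemma}
\begin{proof}
Let $Z_i=\sum_aU_aw^{(i)}_a$, with $Z_0=0$, and let $G_i$ be the total value of the flows of phase $i$. Since $(1+\eps)^x\le1+\eps x$ on $[0,1]$, a call raises $\sum_aU_aw_a$ by at most $\eps\sum_ag(a)w_a\le\eps(1+\eps)\val(g)$. The lower limit $\eps^2/N$ and the rounding errors each add at most $\eps^2$ per phase. So
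\[
Z_i\le\frac{Z_{i-1}}{1+\eps}+2\eps^2+\eps(1+\eps)G_i .
\]
Sum over $i$ and use $\sum_iG_i=(1+\eps)\Phi\val(f)$. The average $\bar Z=\sum_aU_a\bar w_a$ then satisfies $\bar Z\le3\eps+(1+\eps)^3\val(f)$. The lemma follows because $\bar Z\ge\OPT\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As an average of moving cuts, $\bar w$ is a moving cut. The algorithm makes $\tO(1/\eps^3)$ calls, each of which takes time $\tO(h/\eps^3)$. At the end we know the timed values of $f$ to within $\tau$. We round lower estimates of them down to words and apply Lemma~\ref{lem:repair}. This gives an exact flow and loses value $O(mh\tau)$. We round $\bar w$ up and rescale $\eps$ by a constant. The statement about integral flows follows from Theorem~\ref{thm:round} below, with the same moving cut.
\end{proof}

\section{Deterministic Rounding into Integral Flows}\label{sec:round}

In this section we turn our flow into a combination of few integral flows. All CONGEST bounds here use the bandwidth convention.

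\begin{theorem}\label{thm:round}
Let $f$ be an $h$-length flow with $\val(f)\ge\OPT/2$ whose timed values are fixed-point words. One can compute $k=\tO(h/\eps^3)$ integral $h$-length flows $f_j$ and $\eta=\tilde\Theta(\eps^2)$ such that $\eta\sum_jf_j$ is feasible and has value at least $(1-O(\eps))\val(f)$. This takes deterministic:
\begin{enumerate}
\item CONGEST time $\tO(h/\eps+1/\eps^2)$;
\item parallel time $\tO(h/\eps^2+h\min\{h,U_{\max}/\eps\})$ with $m$ processors, using $\tO(m/\eps^2)$ paths in total.
\end{enumerate}
\end{theorem}

Fix an even $\kappa=\Theta(\log N)$ with a large constant. Let $\eta$ be a power of two that is $\Theta(\eps^2/\kappa)$ with a small constant. The scaling factor in the theorem will be $\eta/(1+2\eps)$.

\subsection{Communicating along Walks}

Take the clusters of Lemma~\ref{lem:cover} for a radius $d$. By flooding from the cluster boundaries, each vertex learns a cluster that contains its ball of radius $d$. An \emph{item} has a unique one-word name that specifies a \emph{home} cluster, and only vertices of its home know it. The next lemma uses the clusterwise derandomization of \cite{GKu}.

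\begin{lemma}\label{lem:labels}
Let $Q\le N^{O(1)}$ be a power of two. Suppose each vertex has a cost in $[0,N^{O(1)}]$ that is determined by the labels, in $\{1,\dots,Q\}$, of the items it knows. Suppose that uniform $\kappa$-wise independent labels always give expected total cost at most $X$. Then labels of total cost at most $X+\tau$ can be found in $\tO(d)$ rounds.
\end{lemma}
\begin{proof}
Give each cluster an independent $O(\log^2N)$-bit seed for a $\kappa$-wise independent hash function on names. Label each item using the function of its home. We fix the seeds by conditional expectations, one partition at a time and one bit at a time. For both values of the next bit, a cluster sums the conditional expected costs of its vertices over its tree, to word precision, and broadcasts the better value. The cost of a vertex depends on only one seed in each partition, so the clusters of a partition can act simultaneously.
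\end{proof}

A \emph{named walk} crosses at most $d$ links, in either direction. Its vertices know its name, their positions on it and their links on it. Its home contains the ball of radius $d$ around one of its vertices.

\begin{lemma}\label{lem:route}
Suppose that named walks cross each arc $a$ at most $cU_a$ times in total. Then one word can be passed along every walk, in either direction, in $\tO(c+d)$ rounds.
\end{lemma}
\begin{proof}
We may assume that $c$ is a power of two. Label each walk with a delay $\delta\in\{1,\dots,c\}$, and let it cross its $i$th link in slot $\delta+i$. For random labels, the expected number of walks that cross $a$ in a given slot is at most $U_a$. By Lemma~\ref{lem:tail}, this number exceeds $3\kappa U_a$ with probability at most $8\cdot2^{-\kappa/2}$. Let the cost of a vertex count such pairs of an out-arc and a slot. Lemma~\ref{lem:labels} finds delays of cost $0$, and then each slot takes $O(\kappa)$ rounds. For the other direction, run the schedule backward.
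\end{proof}

Now consider a set $E$ of copies of arcs, with at most $cU_a$ copies of each arc $a$. Suppose each vertex pairs up some of the ends of copies incident to it. This partitions $E$ into open and closed trails.

\begin{lemma}\label{lem:pieces}
For $L\ge2$, the trails can be split into named walks, called \emph{pieces}, in $\tO(c+L)$ rounds. Each piece has fewer than $2L$ copies. Whenever two distinct pieces meet on a trail, one of them has at least $L$ copies. In particular, there are at most $2|E|/L$ such meetings.
\end{lemma}
\begin{proof}
Take $d=2L$ and start with every copy as its own piece. Call a piece \emph{short} if it has fewer than $L$ copies. Form the graph whose edges are the meetings of distinct short pieces. It has maximum degree $2$, so a maximal matching can be found in $O(\log^*N)$ of its rounds \cite{PR}. We simulate each of these rounds by Lemma~\ref{lem:route}.

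Merge each matched pair under the name of one of its two pieces. One more pass along the old pieces distributes the new names and positions, so Lemma~\ref{lem:route} applies again. The matching contains at least a third of the edges, and merging creates no new edge. After $O(\log N)$ iterations no edge remains.
\end{proof}

\subsection{Rounding in CONGEST}

Let $\mu$ be the largest power of two that is at most $\min\{\eps/h,\eta\}$.

\paragraph{Step 1: Rounding to Multiples of $\mu$.} Suppose that all timed values are multiples of a power of two $\nu<\mu$. Let $E$ be the set of copies in $D^{(h)}$ whose value is an odd multiple of $\nu$. Then $|E|\le h\val(f)/\nu$, and $E$ has at most $h$ copies of each arc. Each internal node meets an even number of copies in $E$ and pairs them all up. Apply Lemma~\ref{lem:pieces} with $c=h$ and $L=\Theta(h\log N/\eps)$.

Traverse each piece, adding $\nu$ to the copies crossed forward and subtracting $\nu$ from those crossed backward. Sources occur only at the ends of a piece, and we choose its direction so that their total outflow does not fall. All values are now multiples of $2\nu$. Imbalance arises only where distinct pieces meet, and it totals at most $2\nu\cdot2|E|/L\le4h\val(f)/L$. We remove it by Lemma~\ref{lem:repair} and double $\nu$.

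After $O(\log N)$ repetitions we have a flow $f'$ in multiples of $\mu$ with $\val(f')\ge(1-\eps)\val(f)$. Each copy has gained less than $\mu$, so $f'(a)\le U_a+h\mu\le(1+\eps)U_a$.

\paragraph{Step 2: Naming the Paths.} Split each copy $(a,t)$ into $f'(a,t)/\mu$ unit copies. At each internal node, pair incoming with outgoing unit copies. The resulting trails are $S$-$T$ walks of length at most $h$. Lemma~\ref{lem:pieces} with $c=2/\mu$ and $L=h+1$ makes each of them a single named walk.

We erase loops by passing a token along each walk. Whenever the token is at a vertex and is not skipping, it skips the arcs up to the last visit to that vertex. We now have $p=\val(f')/\mu$ named simple paths, at most $(1+\eps)U_a/\mu$ of which use $a$. We continue to communicate along the original walks.

\paragraph{Step 3: Sampling and Coloring.} Let $Q$ be the least power of two that is at least $2h/(\eps\mu)$. Let $k=Q\mu/\eta$, which is $\tO(h/\eps^3)$ and at most $Q$. Label the paths from $\{1,\dots,Q\}$, and \emph{select} those with label at most $k$. A \emph{conflict} is a selected path together with an arc $a$ on it that is used by at least $U_a$ other paths with the same label. An arc is \emph{overloaded} if more than $(1+2\eps)U_a/\eta$ selected paths use it.

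Under random labels, a path is selected with probability $\mu/\eta$. Given its label, Markov's inequality shows that it has a conflict at a given arc with probability at most $2/(\mu Q)\le\eps/h$. By Lemma~\ref{lem:tail}, an arc is overloaded with probability at most $8\cdot2^{-\kappa/2}$.

Charge $1$ for each unselected path, $1$ for each conflict and $4N/\mu>2p$ for each overloaded arc. These costs are known at the first vertices of the paths and at the tails of the arcs. Their expected total is at most $p-(1-\eps)p\mu/\eta+\tau$. So Lemma~\ref{lem:labels} finds labels under which no arc is overloaded and at least $(1-\eps)\val(f')/\eta-2\tau$ selected paths have no conflict.

Discard the other paths using Lemma~\ref{lem:route}, and let $f_j$ consist of the remaining paths with label $j$. Each $f_j$ is integral and feasible, and $\frac\eta{1+2\eps}\sum_jf_j$ is feasible and has the claimed value. The three steps take $\tO(h/\eps+1/\mu)$ rounds, which proves item 1 of Theorem~\ref{thm:round}.

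\subsection{Rounding in Parallel}

We first list the walks of the flow, in the cheaper of two ways.
\begin{itemize}
\item A flow in an $h$-layer DAG with $m'$ arcs can be decomposed into at most $m'$ paths in time $\tO(h)$ with $m'$ processors \cite[\S10]{HHS}. Applied to $D^{(h)}$, this gives walks with $O(mh^2)$ arcs in total.
\item Steps 1 and 2 with $\mu=\Theta(\eps/h)$ can be run by list ranking, without cutting the trails. This gives walks with $O(mhU_{\max}/\eps)$ arcs in total and loads at most $(1+\eps)U_a$.
\end{itemize}
In both cases no value is lost and the work is near-linear in the stated size. We erase loops by sorting and pointer jumping.

\paragraph{Sampling.} For a path $P$ with value $f_P$, let $u_P=\lceil\min_{a\in P}U_a/2\rceil$, and let $u^*=\max_P u_P\le\OPT$. We round $f_P/(\eta u_P)$ to an integer by applying Lemma~\ref{lem:lattice} to the fractional parts. Each arc $a$ has a row with entries $u_P/U_a$ for $P\ni a$, and one more row has entries $u_P/u^*$. Before rounding, an arc row totals at most $(1+\eps)/\eta$ and the last row totals at least $1/(2\eta)$. By the choice of $\eta$, the error is at most $\eps/\eta$ in an arc row and at most an $\eps$ fraction in the last row.

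We obtain a multiset of paths $P$, each carrying the integer amount $u_P$. Their total amount is $u\ge(1-\eps)\val(f)/\eta$, and their loads are at most $(1+2\eps)U_a/\eta\le2U_a/\eta$. Each path carries at least half of the capacity of its bottleneck arc, so there are at most $4m/\eta$ paths.

\paragraph{Coloring.} Given a coloring of these paths, let
\[
Y=\sum_a\frac2{U_a}\sum_{P,P'}u_Pu_{P'},
\]
where the inner sum is over ordered pairs of distinct paths through $a$ that have the same color. With a single color, $Y\le4hu/\eta$.

We add color bits by the method of Luby \cite{Luby}. Give the paths distinct binary names. Appending to each color the inner product modulo $2$ of the name with a random vector halves $Y$ in expectation. We fix this vector one coordinate at a time. Two paths whose names differ on the unfixed coordinates get the same bit with probability $1/2$, and for all other pairs the outcome is already determined. So each conditional expectation is a combination of squares of group totals. We compute it by sorting the path-arc incidences by arc, color, unfixed part of the name and partial inner product. With $k=O(h/(\eps\eta))$ colors we reach $Y\le\eps u$.

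Discard $P$ if, on some arc $a\in P$, the other paths of its color carry at least $U_a/2$. This discards a total amount of at most $Y$. Each color now has an integer load less than $U_a/2+\lceil U_a/2\rceil$ on $a$, and so at most $U_a$. The color classes are the flows $f_j$. The coloring takes $\tO(mh/\eta)$ work and $\tO(1)$ depth, which proves item 2 of Theorem~\ref{thm:round}.

\section{Application: Maximal and Maximum Disjoint Paths}\label{sec:paths}

\begin{theorem}
In deterministic CONGEST, one can find an $O(h)$-approximately maximum set of arc-disjoint $S$-$T$ paths of length at most $h$ in $\tO(h)$ rounds. One can find a maximal such set in $\tO(h^2)$ rounds.
\end{theorem}
\begin{proof}
Use unit capacities and a constant $\eps$. Compute $f$ by Theorem~\ref{thm:main} and run Steps 1 and 2. In Step 3, select only the label $1$ and drop the charge for overloaded arcs. The same calculation leaves at least $(1-\eps)p/Q-\tau=\Omega(\OPT/h)$ selected paths without conflicts. These paths are arc-disjoint.

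For a maximal set, delete the arcs of these paths and repeat. Within $O(h)$ repetitions the fractional optimum must halve, since otherwise we would have found more disjoint paths than it allows. After $O(h\log N)$ repetitions it is below $1$, so no short path remains.
\end{proof}

The reductions of \cite[\S13.2]{HHS} give the same bounds for the undirected and vertex-disjoint variants.

\section{Application: Multi-Commodity Flows}\label{sec:multi}

Suppose that $r\le N$ pairs $(S_i,T_i)$ share the capacities and that we maximize the total value. A moving cut must now give weight at least $1$ to the short walks of every pair.

\begin{theorem}
A $(1\pm\eps)$-approximate pair for $r$ commodities can be computed deterministically in parallel time $\tO(h/\eps^6)$ with $rm$ processors, and in CONGEST time $\tO(rh/\eps^6)$.
\end{theorem}
\begin{proof}
Let each commodity have its own pruned arc set, potentials and clock network, and let $\R(H,W)$ contain the walks of all commodities. Lemmas~\ref{lem:pin} and~\ref{lem:clock} hold for each commodity separately. In Section~\ref{sec:solver} the networks share only the rows of the arcs. The columns of $B$ still have norm at most $3$, so the analysis there is unchanged. Section~\ref{sec:mw} uses only Theorem~\ref{thm:oracle}. The number of states per vertex grows by a factor of $r$.
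\end{proof}

This makes the depth of the multi-commodity algorithm of \cite{HJLSW} linear in $h$.

\section{Conclusion and Future Work}

For constant $\eps$, the deterministic CONGEST complexity of $h$-length flows and moving cuts is $\tilde\Theta(h)$. We leave three questions open.
\begin{enumerate}
\item We do not claim that the dependence on $\eps$ is optimal. One factor of $1/\eps^3$ comes from the clocks and one from multiplicative weights. Is $\tO(h/\eps)$ possible?
\item For large capacities, our integral decomposition uses the bandwidth convention in CONGEST and up to $\tO(h^2)$ extra time in parallel. Can either be avoided?
\item Can a maximal set of $h$-length disjoint paths be found in $\tO(h)$ rounds?
\end{enumerate}

\end{document}
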